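\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\CS}{\mathrm{CS}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Ll}{\mathsf{L}}
\newcommand{\Rr}{\mathsf{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The Power and the Limits of Bounds for\\
Higher-Dimensional Orthogonal Packing Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The conservative scales of Fekete and Schepers give lower bounds on the number
of containers needed for a set of $d$-dimensional boxes. We ask how close these
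bounds, or any efficiently computable bounds, can come to the optimum. We give
explicit scales that are asymptotically within a factor $1.675^d$ of the optimum,
together with a packing algorithm. For large $d$ this improves Caprara's factor
$1.691^{d-1}$. On some instances, every conservative scale is off by a factor
$(7/6)^{\lfloor d/7\rfloor}$. Our main result is that an exponential loss cannot
be avoided by any method: under the Exponential Time Hypothesis, for every large
fixed $d$, no polynomial-time bound or algorithm achieves the factor $2^{cd}$,
where $c>0$ is an absolute constant. The best achievable factor is therefore
$2^{\Theta(d)}$. The same holds for strip packing and for the orthogonal knapsack
problem.
\end{abstract}

\section{Introduction}

Cutting stock, container loading and scheduling with several resources all lead
to the task of placing axis-parallel boxes in as few identical containers as
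possible. Exact algorithms for this task depend on lower bounds that are quick to
evaluate, the simplest being the total volume of the boxes. Fekete and
Schepers~\cite{FS} showed that the volume remains a lower bound if each coordinate
is first rescaled in a way that preserves one-dimensional feasibility. These
\emph{conservative scales} unify and dominate the bounds known before. Methods
for finding good scales were developed by Caprara and Monaci~\cite{CM} and by
Belov et al.~\cite{BKRS}.

Fekete and Schepers gave no performance guarantee in higher dimensions. One
follows from the work of Caprara~\cite{Cap}, whose algorithm comes asymptotically
within a factor arbitrarily close to $T_\infty^{d-1}$ of a scaled volume, where
$T_\infty\approx1.691$. Better algorithms are known for $d=2$~\cite{BK} and
$d=3$~\cite{KKR}, but the base of the exponential has not changed. Much less is
known in the other direction. There is no asymptotic approximation scheme for
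$d\ge2$ unless $\mathrm{P}=\mathrm{NP}$~\cite{BCKS}, and for fixed $d$ the best
hardness factor we know of is $1+1/2196$~\cite{CC}. If $d$ is part of the input,
Ray and Sandeep~\cite{RS} obtain $d^{1-\eps}$. The true dependence on $d$ is among
the open problems of the survey~\cite{CKPT}; see also~\cite{KKR,RS}.

In this paper we determine this dependence up to the base of the exponential.
\begin{itemize}
\item Four explicit dual feasible functions give a bound that is within a factor
$1.675^d$ of the optimum (Theorem~\ref{thm:upper}). This is better than
$T_\infty^{d-1}$ for $d\ge56$.
\item Even the best conservative scale can be off by a factor
$(7/6)^{\lfloor d/7\rfloor}$ (Theorem~\ref{thm:gap}).
\item Under the Exponential Time Hypothesis (ETH), every polynomial-time lower
bound is off by a factor $2^{\Omega(d)}$, even if the degree of the polynomial may
depend on $d$ (Theorem~\ref{thm:main}).
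\end{itemize}
Fekete and Schepers suggested that stronger bounds might come from considering
several boxes at a time. In the worst case, such bounds can improve no more than
the base.

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:dff} presents the new
dual feasible functions, and Section~\ref{sec:cs} the limits of conservative
scales. Sections~\ref{sec:labels} and~\ref{sec:shapes} supply the two parts of our
reduction, a system of labels and a family of shapes. Section~\ref{sec:bounds}
combines them to prove the main result.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic Setup}

An instance is a finite set $V$ of boxes with rational sizes $w(b)\in(0,1]^d$. The
container is the unit cube. We write $[n]=\{1,\dots,n\}$, and $\log$ is the binary
logarithm. For matrices, $\|\cdot\|$ is the spectral norm and $\one$ is the
all-ones matrix.

A function $u:[0,1]\to[0,1]$ is \emph{dual feasible} if $\sum x_j\le1$ implies
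$\sum u(x_j)\le1$ for all finite sequences in $[0,1]$. A \emph{conservative scale}
is a nonnegative size function $w'$ such that $\sum_{b\in S}w_i(b)\le1$ implies
$\sum_{b\in S}w'_i(b)\le1$, for all $S\subseteq V$ and $i\in[d]$. Applying a dual
feasible function in each coordinate gives a conservative scale. We put
$\vol_{w'}(V)=\sum_{b\in V}\prod_iw'_i(b)$, and let $\CS(V)$ be its maximum over
all conservative scales.

\subsection{Orthogonal Packings}

Boxes are products of half-open intervals and may not be rotated. Two boxes in a
container must have disjoint projections in some coordinate.

Our examples use \emph{lettered} coordinates. Such a coordinate has a
\emph{direction} $\eps\in\{+1,-1\}$. In it, each box has one of the letters
$\Ll,\Rr,*$, and a box with letter $\Ll$ or $\Rr$ has a \emph{value}
$v\in(0,\frac12]$. The sizes are
\[
\Ll:\ \frac35+\frac{\eps v}{10},\qquad
\Rr:\ \frac25-\frac{\eps v}{10},\qquad *:\ 1 .
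\]
Small perturbations of sizes are used in~\cite{BCKS}, and three kinds of sizes in
a similar way in~\cite{RS}.

\begin{lemma}\label{lem:side}
Suppose that the boxes in a container have nonnegative weights, and that each has
at most $r$ letters $\Rr$. Then a subset with at least $2^{-r}$ of the weight has
the following property. If two of its boxes have disjoint projections in a
lettered coordinate of direction $\eps$, then their letters there are $\Ll$ and
$\Rr$, and their values satisfy $\eps(v_\Ll-v_\Rr)\le0$.
\end{lemma}

\begin{proof}
An $\Rr$-interval is longer than $\frac13$, so it contains $\frac13$ or $\frac23$.
Choose one of these two points at random in each lettered coordinate, and keep a
box if all its $\Rr$-intervals contain the chosen points. A box survives with
probability at least $2^{-r}$, and surviving $\Rr$-intervals in the same coordinate
overlap. Any other two intervals can be disjoint only if their lengths add up to
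at most $1$.
\end{proof}

\subsection{Objective Functions}

We use the problem names of~\cite{FS}. The bin packing problem OBPP-$d$ asks for
the least number $\OPT(V)$ of containers holding $V$. The strip packing problem
SPP-$d$ minimizes the height of one container with a unit base. The knapsack
problem OKP-$d$ maximizes the weight packed into one unit container.

The theorem of Fekete and Schepers~\cite[Corollary~8 and Lemma~12]{FS} states that
\begin{equation}\label{eq:FS}
\CS(V)\le\OPT(V).
\end{equation}
A bound $L$ for OBPP-$d$ has \emph{ratio} $\rho$ if
$L(V)\le\OPT(V)\le\rho L(V)+O(1)$ for all $V$, where the additive constant may
depend on $d$. An algorithm that uses at most $\rho\,\OPT+O(1)$ containers yields a
bound of ratio $\rho$.

\section{Dual Feasible Functions}\label{sec:dff}

We start from the harmonic function, given by $f(x)=1/\lfloor1/x\rfloor$ for
$x>\frac1{32}$ and $f(x)=\frac{16}{15}x$ for $x\le\frac1{32}$. It satisfies
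\begin{equation}\label{eq:f}
x\le f(x)\le(1+1/j)\,x\qquad(x\le1/j,\ j\in[15]).
\end{equation}
Call $\prod_if(w_i(b))$ the \emph{$f$-volume} of $b$. The following result is due
to Caprara~\cite{Cap}; in this form it is the guarantee of the algorithm
$\mathtt{fullh}_{32}$ in~\cite{Sha}.

\begin{prop}\label{prop:harm}
Boxes of total $f$-volume $W$ can be packed in polynomial time into at most
$W+32^d$ containers.
\end{prop}

We gain on this by placing small sizes next to sizes slightly above $\frac12$. A
size has \emph{type} $1$ if it lies in $(\frac12,\frac35]$, type $2$ if it is at
most $\frac25$, and type $3$ otherwise. Put
\[
(\alpha_1,\alpha_2,\alpha_3)=(0.585,\,0.597,\,0.658),\qquad
(\beta_1,\beta_2,\beta_3)=(1,\,\tfrac23,\,1).
\]
For $x$ of type $t$, let $u(x)=\alpha_tf(x)$, $u_t(x)=\beta_tf(x)$, and
$u_{t'}(x)=0$ for $t'\ne t$.

\begin{lemma}
The functions $u,u_1,u_2,u_3$ are dual feasible.
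\end{lemma}

\begin{proof}
For $u_1$ and $u_3$ this is clear, and for $u_2$ it follows from~\eqref{eq:f}. For
$u$, take sizes of sum at most $1$. If none exceeds $\frac12$, use that
$u(x)\le x$ on $[0,\frac12]$.

Suppose that one size has type $1$. If another exceeds $\frac25$, the rest add up
to less than $\frac1{10}$, and the $u$-sum is at most
$0.585+0.329+0.597\cdot0.11<1$. Otherwise we distinguish whether one of the other
sizes exceeds $\frac13$. By~\eqref{eq:f}, their $f$-sum is at most
$\max\{\frac12+\frac76\cdot\frac16,\ \frac43\cdot\frac12\}=\frac{25}{36}$, and
$0.585+0.597\cdot\frac{25}{36}<1$.

Suppose finally that one size exceeds $\frac35$. The others have type $2$ and
$f$-sum at most
$\max\{\frac12+\frac{16}{15}\cdot\frac1{15},\ \frac43\cdot\frac25\}<0.572$, and
$0.658+0.597\cdot0.572<1$.
\end{proof}

\begin{theorem}\label{thm:upper}
Let $L(V)$ be the largest volume of $V$ under the scales $(u,\dots,u)$ and
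$(u_{t_1},\dots,u_{t_d})$, $t\in[3]^d$. Then $L(V)\le\OPT(V)$. For fixed $d$, a
packing into $1.675^dL(V)+O(1)$ containers can be found in polynomial time.
\end{theorem}

\begin{proof}
The first claim follows from~\eqref{eq:FS}. For $t\in[3]^d$, let $W(t)$ be the
$f$-volume of the boxes with type vector $t$. A \emph{$t$-cell} is a box whose
$i$th size is $\frac35$ if $t_i=1$, either $\frac25$ or $1$ if $t_i=2$, and $1$ if
$t_i=3$. Its \emph{capacity} is $4^{-e}$, where $e$ counts its sizes $\frac25$.

We have $f(5x/3)=f(x)$ on type $1$. On type $2$ we have $f(5x/2)\le4f(x)$:
use~\eqref{eq:f} for $x\le\frac15$, and $f(x)\ge\frac14$ otherwise. Now take
$t$-cells of total capacity at least $W(t)$. Distribute the boxes of type $t$
greedily among the at most $2^d$ kinds of cells, and apply
Proposition~\ref{prop:harm} to each kind after rescaling. This packs the boxes
into these cells and $O(1)$ further ones.

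For a prefix $\tau\in[3]^j$, define $N(\tau)=W(\tau)$ if $j=d$, and otherwise
\[
N(\tau)=\max\{N(\tau1),\ \tfrac34N(\tau1)+N(\tau2)\}+N(\tau3).
\]
We claim that there is a nonnegative combination of layouts of cells in the last
$d-j$ coordinates, of total weight $N(\tau)$, that provides capacity $W(t)$ for
every $t$ extending $\tau$. Assume this for $\tau1,\tau2,\tau3$. With weight
$N(\tau1)$, cut coordinate $j+1$ into slabs of widths $\frac35$ and $\frac25$, and
fill them with the mixtures of layouts for $\tau1$ and $\tau2$. Add uncut layouts
for $\tau2$ with weight $\max\{0,N(\tau2)-\frac14N(\tau1)\}$, and for $\tau3$ with
weight $N(\tau3)$. This proves the claim. There are $O(1)$ different layouts, so
rounding up their weights gives a packing into $N(\emptyset)+O(1)$ containers.

With $t$ ranging over the extensions of $\tau$, put
\[
X(\tau)=\sum_tW(t)\prod_{i>j}\alpha_{t_i},\qquad
Y(\tau)=\max_tW(t)\prod_{i>j}\beta_{t_i}.
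\]
Both $X(\emptyset)$ and $Y(\emptyset)$ are at most $L(V)$. It remains to show that
$N(\tau)\le1.675^{d-j}X(\tau)^{20/21}Y(\tau)^{1/21}$, which is clear for $j=d$. For
$j<d$ we have $N(\tau)=\sum_ay_aN(\tau a)$ with $y=(1,0,1)$ or $y=(\frac34,1,1)$.
Since $X(\tau)=\sum_a\alpha_aX(\tau a)$ and $Y(\tau a)\le Y(\tau)/\beta_a$,
H\"older's inequality gives
\[
\sum_ay_aX(\tau a)^{20/21}Y(\tau a)^{1/21}\le X(\tau)^{20/21}Y(\tau)^{1/21}
\Bigl(\sum_a\frac{y_a^{21}}{\alpha_a^{20}\beta_a}\Bigr)^{1/21}.
\]
The three numbers $\alpha_a^{-20}/\beta_a$ are less than $45400$, $45400$ and
$4400$. For both choices of $y$, the last sum is thus less than
$50000<1.675^{21}$, and the induction is complete.
\end{proof}

\section{Conservative Scales}\label{sec:cs}

A conservative scale sees one coordinate at a time, and so it can hardly tell
equal values from nearly equal ones. A packing can. To show this we use the rank
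argument for the Sperner capacity~\cite{Blo,CFGLS}, with a $7\times7$ matrix that
also occurs in the study of fooling sets~\cite{FHLT}.

\begin{theorem}\label{thm:gap}
Let $r=\lfloor d/7\rfloor\ge1$. For every $N$ there is an instance of OBPP-$d$ with
$\OPT(V)\ge(7/6)^rN$ and $\CS(V)\le N+d\,7^r$.
\end{theorem}

\begin{proof}
Take one box $(m,\alpha)$ for each $m\in[N]$ and $\alpha\in\Z_7^r$. Each box has a
single value in $(\frac{m-1}{2N},\frac m{2N})$, and all values are different. For
$j\in[r]$ and $p\in\Z_7$ there is a lettered coordinate of direction $+1$. The
letter is $\Rr$ if $\alpha_j=p$, it is $\Ll$ if $\alpha_j-p\in\{1,2,4\}$, and it is
$*$ otherwise. All remaining sizes are $1$.

Let $A(p,q)=0$ if $q-p\in\{1,2,4\}$, and $A(p,q)=1$ otherwise. The rows of $A$ are
the complements of the lines of the Fano plane, so $A$ has rank $3$ over $\F_2$.
Apply Lemma~\ref{lem:side} to a container. If $(m,\alpha)$ and $(m',\alpha')$
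survive and the first has the larger value, then $\alpha'_j-\alpha_j\in\{1,2,4\}$
for some $j$. So $A^{\otimes r}$, evaluated on the survivors in the order of their
values, is triangular with unit diagonal. Hence there are at most $3^r$ survivors,
and at most $6^r$ boxes in the container.

Now let $w'$ be a conservative scale. In a lettered coordinate $i$, let $a_i(m)$ be
the largest scaled size of an $\Ll$-box with first entry at most $m$. Let $b_i(m)$
be the largest scaled size of an $\Rr$-box with first entry at least $m$, and put
$b_i(N+1)=0$. Then $a_i(m)+b_i(m+1)\le1$.

Fix $m$, and give the $7^r$ boxes $(m,\alpha)$ the sizes $a_i(m)$, $b_i(m+1)$ and
$1$ in place of $\Ll$, $\Rr$ and $*$. Any two of them have the letters $\Ll$ and
$\Rr$ in some coordinate. They fit into one container if all $\Ll$-intervals are
placed on the left and all $\Rr$-intervals on the right, so their total volume is
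at most $1$. Under $w'$, the volume of each box is larger by at most
$\sum_i(b_i(m)-b_i(m+1))$. Summing over $m$ gives $\vol_{w'}(V)\le N+d\,7^r$.
\end{proof}

\section{Labels}\label{sec:labels}

We now turn to arbitrary polynomial-time bounds. The values of our boxes will
encode \emph{labels}, which are partial assignments for a Boolean formula. In this
section we show that, if the formula is unsatisfiable, many consistent tuples of
labels cannot be arranged so that each label depends on few coordinates.

The labels are a form of the birthday repetition of Aaronson, Impagliazzo and
Moshkovitz~\cite{AIM}, and the count in Lemma~\ref{lem:indep} is modelled on
Manurangsi's~\cite{Man}. Since every box has to be packed, every label must be
usable if the formula is satisfiable. As Feige and Kilian~\cite{FK} did for graph
coloring, we obtain this from zero knowledge. We use the three-party sharing
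of~\cite{IKOS,GMO}.

\subsection{Sites and Entries}

By~\cite{IPZ}, ETH implies that 3SAT with $m_0$ clauses cannot be decided in time
$2^{o(m_0)}$. Dinur's theorem~\cite{Din}, followed by the degree reduction
of~\cite{PY}, transforms such a formula in polynomial time into one with
$m_0(\log m_0)^{O(1)}$ clauses and $O(1)$ occurrences of each variable. A
satisfiable formula stays satisfiable (the \emph{yes case}). Otherwise every
assignment violates a constant fraction of the clauses (the \emph{no case}).

Replace each clause $l_1\vee l_2\vee l_3$ by the equations $x=(1+l_1)(1+l_2)$ and
$x(1+l_3)=0$ over $\F_2$, where $x$ is a new variable. After adding unused
variables, each equation $e$ has the form $q_e=0$, with $q_e$ of degree at most two
in three variables. Think of each variable as a sum of three \emph{shares}.
A monomial involves at most two shares, so we can write
\[
q_e(x^0+x^1+x^2)=\sum_{p\in\Z_3}q_{e,p}(x^p,x^{p+1}).
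\]
The \emph{sites} are the pairs $(e,p)$ with $p\in\Z_3$, together with dummy sites
that raise their number $n$ to the next power of $4$. An \emph{entry} is a site with
an \emph{answer} in $\F_2^4$. At $(e,p)$, the answer consists of the $p$th shares of
the variables of $e$ and one more bit $y_e^p$. Two entries \emph{clash} if
\begin{itemize}
\item they give different answers at the same site, or
\item they give different values to the same share of a variable, or
\item their sites are $(e,p)$ and $(e,p+1)$, and
$q_{e,p}(x^p,x^{p+1})\ne y_e^p+y_e^{p+1}$.
\end{itemize}
A set of entries without a clash is \emph{consistent}. Two sites are \emph{near} if
they are equal or their equations have a common variable. Each site is near $O(1)$
sites, and clashing entries have near sites. A set of sites is \emph{scattered} if
none of its members is near two others.

\begin{lemma}\label{lem:sites}
(a) There is an absolute constant $c_1>0$ such that, in the no case, every
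consistent set has at most $(1-c_1)n$ entries.

(b) Every scattered set has a consistent assignment of answers. In the yes case,
there is a random consistent assignment $\pi$ to all sites whose restriction to any
scattered set is uniform among the consistent assignments of that set.
\end{lemma}

\begin{proof}
(a) A consistent set has at most one entry per site, and it defines at most one
value for each share. Complete the shares arbitrarily and add them up. Summing the
three checks shows that the result satisfies each equation whose three sites are
present. So a constant fraction of the equations miss a site.

(b) A scattered set sees at most two shares of any variable and at most two sites
of any equation. Its consistent assignments are obtained by freely choosing the
shares it sees, one bit $y$ for each equation it meets, and the answers at dummy
sites. A second bit $y$ of an equation is then determined.

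In the yes case, split a satisfying assignment into uniformly random shares. The
three checks of an equation then have exactly two solutions $y_e$, which are
complementary. Choose one at random, and give random answers at dummy sites. The
free choices just listed are independent and uniform.
\end{proof}

\subsection{Questions and Records}

Identify the sites with the field $\F_n$. Take a $\Delta$-regular multigraph on
$\F_n$ whose transition matrix $P$ satisfies $\|P-\one/n\|\le c_1/128$. A fixed power
of the Margulis--Gabber--Galil graph will do~\cite[Section~8]{HLW}, so $\Delta$ is
an absolute constant.

Let $\ell=\lceil n^{0.6}\rceil$, and fix distinct $\xi_1,\dots,\xi_\ell\in\F_n$. A
\emph{question} consists of a walk $x_1,\dots,x_\ell$ in this multigraph and a
polynomial $h$ of degree at most two over $\F_n$. It has $\ell$ \emph{slots}, with
the sites $x_j+h(\xi_j)$. For a random question, these sites are uniform and
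$3$-wise independent. Let $Q$ be the set of questions and $\kappa=|Q|$. A
\emph{label} is a question with an answer for each slot. There are
$16^\ell\kappa\le2^{C_0\ell}$ labels, where $C_0$ is an absolute constant.

Fix a set of $s$ \emph{indices}, where $s$ is a constant and $n$ is large. For a set
$F$ of indices, call $z\in Q^F$ \emph{regular} if none of its $|F|\ell$ slots is near
two others, and at most $\ell/4$ are near another one. For random $z$, the expected
number of slots near two others is $O(\ell^3/n^2)=o(1)$. The expected number of
near pairs is $O(\ell^2/n)=o(\ell)$. So at least half of all $z$ are regular.

A \emph{record} on $F$ is a tuple $(Y_i)_{i\in F}$ of labels whose questions form a
regular tuple $z$ and whose entries are consistent. By Lemma~\ref{lem:sites}(b), the
number $\nu(z)$ of records with questions $z$ satisfies
$2^{(4|F|-1)\ell}\le\nu(z)\le2^{4s\ell}$. Put $B=2^{(4s+1)\ell}$. Let $\mathcal R_F$
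be the list that contains $\lfloor B/(2\nu(z))\rfloor$ copies of each record with
questions $z$, for all regular $z$. Then
\begin{equation}\label{eq:list}
|\mathcal R_F|\ge B\kappa^{|F|}/8,\quad\text{and each record has at most }
2^{(4(s-|F|)+2)\ell}\text{ copies.}
\end{equation}

\begin{lemma}\label{lem:cover}
In the yes case, there are assignments $\pi_1,\dots,\pi_B$ to all sites with the
following property. For every $F$, the list $\mathcal R_F$ can be mapped injectively
to $[B]\times Q^F$, so that a record mapped to $(h,z)$ consists of the questions $z$
answered by $\pi_h$.
\end{lemma}

\begin{proof}
Take $B$ independent copies of $\pi$. The number of copies that produce a given
record is binomial with mean $B/\nu(z)\ge2^\ell$. It falls below half its mean with
probability at most $\exp(-2^\ell/8)$, and there are only $2^{O(\ell)}$ records.
\end{proof}

\subsection{Labels in the No Case}

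Let $r=\lceil32/c_1\rceil$. We write $H$ for entropy, $I$ for mutual information, and
$Y_{-j}$ for $(Y_i)_{i\ne j}$.

\begin{lemma}\label{lem:indep}
In the no case, let $Y_1,\dots,Y_r$ be random labels that always belong to a common
record, with repetitions allowed. Then
\[
\sum_jH(Y_j)\le r\Bigl(\log\kappa-\frac{c_1\ell}4\Bigr)
+O(\sqrt n)\Bigl(1+\sum_jI(Y_j;Y_{-j})\Bigr).
\]
\end{lemma}

\begin{proof}
Let $T=\lceil\sqrt n\rceil$. Given $Y=(Y_1,\dots,Y_r)$, draw independently for each
$j$ a total of $T$ samples from the conditional law of $Y_j$ given $Y_{-j}$. Let $W$
be the collection of all samples. Conditional independence gives
$I(Y;W)\le T\sum_jI(Y_j;Y_{-j})$. As
$H(Y_j)\le H(Y_j\mid W)+I(Y;W)$, it suffices to bound $\sum_jH(Y_j\mid W)$.

Let $D_j$ be the set of entries in the samples for $j$. Let $A_j$ consist of those
entries of $D_j$ that clash with no entry of $\bigcup_{i\ne j}D_i$. No entry of
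$Y_j$ clashes with this union. Given $Y_{-j}$, an entry that lies in $Y_j$ with
probability $p$ lies in $Y_j$ but not in $D_j$ with probability $p(1-p)^T\le1/T$. A
site fills at most two slots of $Y_j$. So the expected number of slots of $Y_j$ with
an entry outside $A_j$ is at most $32n/T$.

Entries from different sets $A_j$ do not clash. Sites used by only one $A_j$
contribute at most $16n$ to $\sum_j|A_j|$. At a site used by several $A_j$, these
sets have a single, common entry, and the common entries form a consistent set. By
Lemma~\ref{lem:sites}(a),
\begin{equation}\label{eq:A}
\sum_j|A_j|\le16n+r(1-c_1)n\le r(1-c_1/2)n.
\end{equation}

Fix $W$ and $j$. Give the entries in $A_j$ weight $1$ and all others weight
$\beta=c_1/128$. The weight $\omega$ of a label is the product over its slots. Let
$a(\sigma)\le16$ be the total weight at site $\sigma$. Its mean is
$\bar a\le|A_j|/n+c_1/8$. For a fixed polynomial $h$, let $G_i$ be the diagonal
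matrix with entries $a(x+h(\xi_i))^{1/2}$. Writing $P=\one/n+(P-\one/n)$ gives
$\|G_iPG_{i+1}\|\le\bar a+c_1/8$. Hence the mean of $\prod_ia(x_i+h(\xi_i))$ over all
walks is at most
\[
\bar a\prod_{i<\ell}\|G_iPG_{i+1}\|\le(|A_j|/n+c_1/4)^\ell .
\]
So the total weight of all labels is at most $\kappa(|A_j|/n+c_1/4)^\ell$. The
inequality $H(X)\le\log\sum_x\omega(x)-\E\log\omega(X)$ now yields
\[
H(Y_j\mid W)\le\log\kappa+\ell\,\E\log(|A_j|/n+c_1/4)+(32n/T)\log(1/\beta).
\]
Sum over $j$, and use~\eqref{eq:A} and the concavity of the logarithm.
\end{proof}

\begin{lemma}\label{lem:depend}
There is an absolute constant $\gamma\in(0,\frac14)$ for which the following holds
in the no case, for fixed $s\ge1/\gamma$ and $\eps>0$ and all large $n$. Let
$|F|\ge(1-\gamma)s$, and let $E\subseteq Q^F$ have at least $\eps\kappa^{|F|}$
points. Map $E$ injectively to the list $\mathcal R_F$, and write $Y_i(z)$ for the
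labels at $z$. Let $S_i$ be the set of those $a\in F$ for which two points of $E$
that differ only in coordinate $a$ have different labels $Y_i$. Then
$|S_i|\ge\gamma s$ for at least $\gamma s$ indices $i\in F$.
\end{lemma}

\begin{proof}
Let $z$ be uniform on $E$. Terms $O(1)$ may depend on $s$ and $\eps$. For disjoint
$A,A'\subseteq F$ we have
\begin{equation}\label{eq:unif}
|A|\log\kappa-O(1)\le H(z_A\mid z_{A'})\le|A|\log\kappa.
\end{equation}
For $a\notin S_i$, the label $Y_i$ is a function of $z_{F\setminus a}$. Therefore
\[
H(z\mid z_{S_i},Y_i)\ge\sum_{a\notin S_i}H(z_a\mid z_{F\setminus a})
\ge H(z\mid z_{S_i})-O(1),
\]
which means that $H(Y_i\mid z_{S_i})=O(1)$.

Suppose that the lemma fails, and let $F_0=\{i\in F:|S_i|<\gamma s\}$. Then
$|F\setminus F_0|<\gamma s$ and $|F_0|\ge s/2$. Let $U$ be the set of coordinates
that lie in $S_i$ for more than a fraction $\sqrt\gamma$ of all $i\in F_0$. Then
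$|U|\le\sqrt\gamma\,s$. By~\eqref{eq:list}, the entropy of the whole record is at
least $|F|\log\kappa-6\gamma s\ell-O(1)$. Subtracting the entropies of $z_U$ and of
the labels outside $F_0$, we get
\begin{equation}\label{eq:avg}
\frac1{|F_0|}\sum_{i\in F_0}H(Y_i\mid z_U)\ge\log\kappa-(12+4C_0)\sqrt\gamma\,\ell-O(1).
\end{equation}

Fix $i$, order $F\setminus U$, and put $\delta_a=I(Y_i;z_a\mid z_U,z_{<a})$. Then
$\sum_a\delta_a\le C_0\ell$. By~\eqref{eq:unif}, conditioning on fewer coordinates
increases such a term by only $O(1)$. The chain rule thus gives, for every
$U'\subseteq F\setminus U$,
\begin{equation}\label{eq:loss}
I(Y_i;z_{U'}\mid z_U)\le\sum_{a\in U'}\delta_a+O(1).
\end{equation}

Choose $i_1,\dots,i_r\in F_0$ independently at random. Let $C$ consist of $U$ and all
coordinates that lie in $S_{i_j}$ for at least two $j$. For each $j$ we have
$C\subseteq U\cup U_j$, where $U_j=\bigcup_{j'\ne j}S_{i_{j'}}\setminus U$. The set
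$U_j$ is independent of $i_j$ and contains any given coordinate with probability at
most $r\sqrt\gamma$. By~\eqref{eq:avg} and~\eqref{eq:loss}, some choice satisfies
\[
\sum_jH(Y_{i_j}\mid z_C)\ge r\bigl(\log\kappa-(12+4C_0+rC_0)\sqrt\gamma\,\ell\bigr)-O(1).
\]
Fix $\gamma$ so that $(12+4C_0+rC_0)\sqrt\gamma\le c_1/8$.

The sets $S_{i_j}\setminus C$ are pairwise disjoint. By~\eqref{eq:unif} and
$H(Y_i\mid z_{S_i})=O(1)$, the mutual information between one chosen label and the
others, given $z_C$, is $O(1)$. Apply Lemma~\ref{lem:indep} for each value of $z_C$
and average. This bounds the same sum by $r(\log\kappa-c_1\ell/4)+O(\sqrt n)$. As
$\sqrt n=o(\ell)$, we have a contradiction.
\end{proof}

\section{Shapes}\label{sec:shapes}

A shape prescribes the letters of a box and the indices of its record. We construct
exponentially many shapes that fit together if their values are equal, but not if
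most values differ. In Section~\ref{sec:cs} all values were ordered in the same
way. Here a packing may use many unrelated orders, so the rank argument has to be
replaced.

\subsection{Construction}

Let $\gamma$ be as in Lemma~\ref{lem:depend}. We choose further constants in this
order:
\begin{itemize}
\item $\delta=2^{-72/\gamma}$, and an integer $D$ with $(1-\gamma/2)^D\le\delta$;
\item a power $\zeta$ of $\frac12$ with $(3\zeta)^{\gamma/8}\le2^{-60}$, so that
$\zeta\le\delta$;
\item $\eta=\min\{\zeta/(2D),\gamma/2\}$ and $t_0=\lceil4/(\eta\gamma)\rceil$;
\item an integer $s_0\ge1/\zeta$ with $e^{\eta\gamma s_0/2}\ge1/\zeta$, and $G=s_0^D$;
\item an integer $g\ge G^5$ that is sufficiently large in terms of all the above.
\end{itemize}
Put $\rho=g^{-1/5}\le\delta$ and $N=Gg$. Finally let $k$ be large, and put $s=ks_0$
and $M=(8\zeta)^{-k}$.

Choose a matrix $\theta\in\{+1,-1,*\}^{g\times g}$ with independent entries, where
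$*$ has probability $\zeta$ and each sign has probability $(1-\zeta)/2$. For each
symbol $o$, let $E_o$ be the indicator matrix of $\theta=o$ divided by the
probability of $o$. The matrix $A=E_o-\one$ has independent bounded entries of mean
zero, so $\E\operatorname{tr}(AA^{\mathsf T})^2=O(g^3)$. By the inequalities of Markov
and Chernoff, we can fix $\theta$ so that
\begin{equation}\label{eq:theta}
\|E_o-\one\|\le\rho g\ \text{ for all }o,\quad
\text{and all rows and columns of }E_*\text{ have mean at most }2.
\end{equation}

The indices are the pairs in $[k]\times[s_0]$, and we call $j\in[k]$ a
\emph{position}. A \emph{key} is a tuple $\lambda\in[s_0]^D$, and we order the $G$
keys linearly. At position $j$, the key $\lambda$ \emph{uses} the indices
$(j,\lambda_1),\dots,(j,\lambda_D)$. A \emph{state} is a pair $(\lambda,a)$ of a key
and a number $a\in[g]$. A \emph{word} $u$ is a sequence of $k$ states.

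\begin{definition}[Shapes]
A \emph{shape} is a word $u$ together with a set $F$ of indices. It \emph{holds}
$\lambda$ at $j$ if $F$ contains all indices used by $\lambda$ at $j$. For every
position $j$, state $(\lambda,a)$ and sign $\eps$, there is a lettered coordinate
$(j,\lambda,a,\eps)$ of direction $\eps$. A shape that holds $\lambda$ at $j$ has the
letter $\Rr$ there if $u_j=(\lambda,a)$, and the letter $\Ll$ if $u_j=(\lambda',a')$
with $\lambda<\lambda'$ and $\theta(a,a')=\eps$. All other letters are $*$.
\end{definition}

A shape has at most $2k$ letters $\Rr$. Consider two shapes with the states
$(\lambda,a)$ and $(\lambda',a')$ at position $j$, where $\lambda\le\lambda'$. They
have the letters $\Ll$ and $\Rr$ in a coordinate of this position exactly if
\begin{equation}\label{eq:LR}
\lambda<\lambda',\qquad\text{both hold }\lambda\text{ at }j,\qquad\theta(a,a')\ne*.
\end{equation}
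The direction of that coordinate is $\theta(a,a')$, and the first shape has the $\Rr$.

\subsection{Collisions}

Let $J\subseteq[k]$ with $|J|\ge\gamma k/2$. A \emph{$J$-marked word} $x$ is a word
together with a number $v_{j\lambda}(x)\in[M]$ for each position and key, and a set
$Z_j(x)$ of keys for each position. We require $|Z_j(x)|\le\delta G$ for $j\in J$.
Later, $Z_j(x)$ will contain the keys at which equal values are possible.

Let $x$ and $y$ have the states $(\lambda,a)$ and $(\lambda',a')$ at $j$, named so that
$\lambda\le\lambda'$. Position $j$ is \emph{blind} if $\lambda=\lambda'$ or
$\lambda\in Z_j(x)\cap Z_j(y)$. Otherwise it has the \emph{sign} $o_j=+1$ if
$v_{j\lambda}(y)\ge v_{j\lambda}(x)$, and $o_j=-1$ if not. We say that $x$ and $y$
\emph{collide} if at every position with $\lambda<\lambda'$, either $\theta(a,a')=*$,
or the position is not blind and $\theta(a,a')=o_j$. In particular, marked words with
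the same underlying word collide.

The next lemma shows that collisions are much more frequent than the symbols $*$
alone would explain. Its first step uses a positive semidefinite product kernel, as
in~\cite{Lov}. The second splits at medians, as in~\cite{Ben}. The third combines
spectral bounds with a polynomial argument, in the spirit of~\cite{Raz,She}.

\begin{lemma}\label{lem:collide}
Let $\mu$ be a distribution on $J$-marked words under which every word has
probability at most $2^{5k}N^{-k}$. Then two independent samples $x,y$ collide with
probability at least $2^{12k}/M$.
\end{lemma}

\begin{proof}
Define a symmetric matrix $K$ on states. For $(\lambda,a)$ and $(\lambda',a')$, its
entry is $1$ if $\lambda=\lambda'$, and $E_*(a,a')$ if $\lambda<\lambda'$. Let $u,u'$ be
the words of $x,y$, and put $K_j=K(u_j,u'_j)$. Call the pair $x,y$ \emph{good} if more
than half of the positions in $J$ are not blind.

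\medskip\noindent\emph{Step 1.} We show that
\begin{equation}\label{eq:step1}
\E\Bigl[1_{\rm good}\prod_jK_j\Bigr]\ge2^{-42k}.
\end{equation}
By~\eqref{eq:theta} we have $\|K-\one\|\le\rho N$, so $K+\rho N\,\mathrm{Id}-\one$ is
positive semidefinite. Hence so is $(K+\rho N\,\mathrm{Id})^{\otimes k}-\one$. It follows
that $\E W\ge1$, where
\[
W=\prod_j\bigl(K_j+\rho N1_{u_j=u'_j}\bigr)
=\sum_{T\subseteq[k]}(\rho N)^{|T|}1_{u_T=u'_T}\prod_{j\notin T}K_j .
\]
For upper bounds we may fix $y$ and take $u$ uniform, at the cost of a factor $2^{5k}$.
The mean of $K_j$ is then at most $2$, also when the key of $u_j$ is given. So the term
$T$ has expectation at most $2^{6k}\rho^{|T|}$. The terms with $\rho^{|T|}\le2^{-8k}$
contribute at most $2^{-k}$ together.

Let $Z'_j(y)$ be $Z_j(y)$ together with the key of $u'_j$. For $j\in J$ it has at most
$2\delta G$ elements. If a pair is not good then, possibly after exchanging $x$ and $y$,
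the key of $u_j$ lies in $Z'_j(y)$ for at least $\gamma k/8$ positions $j\in J$. For
$j\in J$, multiply the $j$th factor of $W$ by $1/\delta$ whenever this happens. For
uniform $u$, each factor still has mean at most $2+4+\rho/\delta\le7$. So the pairs that
are not good contribute at most $2\cdot2^{5k}7^k\delta^{\gamma k/8}\le2\cdot2^{-k}$ to
$\E W$.

The remaining terms thus contribute at least $\frac12$ on good pairs. For each of them
$(\rho N)^{|T|}\le\rho^{-5|T|}\le2^{40k}$, because $\rho N\le g$. Also $K_j=1$ if
$u_j=u'_j$. Their sum is therefore at most $2^{41k}\prod_jK_j$, which
proves~\eqref{eq:step1}.

\medskip\noindent\emph{Step 2.} We partition most pairs into product sets $X\times Y$,
called rectangles, on which all keys, all sets $Z_j$ and all signs are constant.

First split according to the keys and the sets $Z_j$ of both $x$ and $y$. Then carry out
the $kG$ comparisons of $v_{j\lambda}(x)$ with $v_{j\lambda}(y)$ one after the other, in
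rounds. In a round, let $\tau$ be a median of $v_{j\lambda}(x)$ in the current rectangle.
Split both sides into the parts below, at and above $\tau$. The comparison stays
undecided only if both numbers are below $\tau$ or both are above it. This has
conditional probability at most $\frac12$.

After $t$ rounds, the unfinished pairs therefore have probability at most
$2^{kG}(3/4)^t$. For a suitable $t=O(k)$ this is at most $\zeta^k2^{-43k}$. The finished
pairs form at most $C^k$ rectangles, where $C$ \emph{does not depend on $g$}. Since
$\prod_jK_j\le\zeta^{-k}$, the rectangles of good pairs contribute at least $2^{-43k}$
to~\eqref{eq:step1}.

\medskip\noindent\emph{Step 3.} Fix a rectangle $X\times Y$ of good pairs, and a set $P$
of $p=\lceil\gamma k/4\rceil$ positions that are not blind. For $j\in P$, let $K'_j$ be
defined like $K_j$, with $E_{o_j}$ in place of $E_*$. Consider the polynomial
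\[
\Phi(\xi)=\E\Bigl[1_{X\times Y}\prod_{j\notin P}K_j
\prod_{j\in P}\bigl((1-\xi)K_j+\xi K'_j\bigr)\Bigr]
=\sum_{m=0}^pf_m\xi^m=\sum_{m=0}^pb_m\xi^m(1-\xi)^{p-m}.
\]
The contribution of the rectangle to~\eqref{eq:step1} is $\Phi(0)$.

The coefficient $b_m\ge0$ comes from the pairs for which $\theta$ equals $o_j$ at $m$
positions of $P$, and equals $*$ at all other positions with different keys. These pairs
collide, and each has weight at most $\zeta^{-k}(3\zeta)^m$. Let $q$ be the probability
that $(x,y)$ lies in $X\times Y$ and collides. Then
\[
\sum_{m>p/2}b_m\le\zeta^{-k}(3\zeta)^{\gamma k/8}q\le2^{-60k}\zeta^{-k}q.
\]

The keys are fixed on $X$. So the restriction of $\mu$ to $X$ gives a vector on $[g]^k$
with entries at most $2^{5k}g^{-k}$ and sum at most $1$. Its squared length is at most
$2^{5k}g^{-k}$, and the same holds for $Y$. The coefficient $f_m$ is a sum of $\binom pm$
bilinear forms in these two vectors. Each form is a tensor product of $m$ matrices
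$E_{o_j}-E_*$ of norm at most $2\rho g$ and $k-m$ matrices of norm at most $2g$, possibly
transposed. Hence $|f_m|\le\binom pm2^{6k}\rho^m$.

For a polynomial $\Psi$, let $\Lambda(\Psi)$ be the value at $0$ of its Taylor polynomial
of degree $\lceil p/2\rceil-1$ at the point $1$. Then $\Lambda(1)=1$ and
$\Lambda(\xi^m)=0$ for $0<m<p/2$. Moreover, $\Lambda(\xi^m(1-\xi)^{p-m})=0$ for $m\le p/2$.
For all $m$, both $\Lambda(\xi^m)$ and $\Lambda(\xi^m(1-\xi)^{p-m})$ have absolute value at
most $2^m$. Applying $\Lambda$ to the two expansions of $\Phi$ gives
\[
\Phi(0)\le2^p\sum_{m>p/2}b_m+\sum_{m\ge p/2}2^m|f_m|
\le2^{-59k}\zeta^{-k}q+2^{8k}\rho^{\gamma k/8}.
\]
We take $g$ so large that $2^8C\rho^{\gamma/8}\le2^{-44}$. Summing over the rectangles of
good pairs, we obtain
\[
2^{-43k}\le2^{-59k}\zeta^{-k}\Pr[x,y\text{ collide}]+2^{-44k}.
\]
The probability is therefore at least $2^{15k}\zeta^k=2^{12k}/M$.
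\end{proof}

\subsection{A Family of Shapes}

We now pass to a sparse random family, using the algorithm of Kleitman and
Winston~\cite{KW}.

\begin{theorem}\label{thm:family}
For large $k$, there is a family $\mathcal A$ of between $M/2$ and $M$ shapes with the
following properties.
\begin{itemize}
\item[(A1)] Every shape has at least $(1-\gamma)s$ indices.
\item[(A2)] Any two shapes have the letters $\Ll$ and $\Rr$ in some coordinate.
\item[(A3)] Any $t_0$ shapes have fewer than $\gamma s$ indices in common.
\item[(A4)] Let $|J|\ge\gamma k/2$. If the words of a subfamily can be $J$-marked so that no
two collide, then the subfamily has at most $6\cdot2^{-5k}M$ members.
\end{itemize}
\end{theorem}

\begin{proof}
Draw $M$ shapes independently. The word is uniform, and each index is omitted
independently with probability $\eta$. In expectation, $o(M)$ shapes violate (A1). For two
shapes, condition~\eqref{eq:LR} fails at a given position with probability at most
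$1/G+2D\eta+2\zeta\le4\zeta$, and the positions are independent. So the expected number of
pairs violating (A2) is at most $M^2(4\zeta)^k=2^{-k}M$. With probability $1-o(1)$, we can
thus ensure (A1) and (A2) by deleting at most $M/2$ shapes. Property (A3) fails with
probability at most $2^s(Me^{-\eta\gamma s})^{t_0}\le2^se^{-2s}$.

For (A4), fix $J$ and let $\Omega$ be the set of $J$-marked words. We have
$\ln|\Omega|=O(k^2)$. Given a set $X\subseteq\Omega$ in which no two elements collide, start
with $A=\Omega$ and $T=\emptyset$. As long as at least $2^{-5k}N^k$ words occur in $A$,
repeat the following.

Let $\mu$ choose one of these words uniformly, and then one of its markings in $A$
uniformly. By Lemma~\ref{lem:collide}, some $x\in A$ collides with a set of $\mu$-measure at
least $2^{12k}/M$. Take the first such $x$ in a fixed order. If $x\notin X$, delete $x$ from
$A$. If $x\in X$, add it to $T$ and delete from $A$ everything that collides with $x$.

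At the end $X\subseteq A\cup T$, and $A$ is determined by $J$ and $T$. Let $A_u$ be the set
of markings of the word $u$ in $A$. Deleting a fraction $\varphi$ of a nonempty set $A_u$
lowers $\ln(1+|A_u|)$ by at least $\varphi/2$. So each addition to $T$ lowers
$N^{-k}\sum_u\ln(1+|A_u|)$ by at least $2^{7k}/(2M)$. It follows that
$|T|=O(k^2)\,2^{-7k}M$.

Consequently there are only $\exp(O(k^4)\,2^{-7k}M)$ possible sets $A\cup T$, over all $J$
and $X$. As $M\le N^k$, each of them contains at most a fraction $2\cdot2^{-5k}$ of all
words. By Chernoff's bound, the probability that more than $6\cdot2^{-5k}M$ of the sampled
shapes have their word in a given set is at most $\exp(-2\cdot2^{-5k}M)$. A union bound
shows that (A4) holds with probability $1-o(1)$.
\end{proof}

\section{Bounds for Orthogonal Packing Problems}\label{sec:bounds}

\subsection{The Instance}

Fix a large $k$ and a family $\mathcal A$ as in Theorem~\ref{thm:family}. These do not depend
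on the formula. For each shape in $\mathcal A$, with index set $F$, and each element of the
list $\mathcal R_F$, we create one box.
\begin{itemize}
\item There is one \emph{index coordinate} for each index $i$. In it, the box has size
$1/\kappa$ if $i\in F$, and size $1$ otherwise.
\item In the lettered coordinates, the box has the letters of its shape. Suppose that the
shape holds $\lambda$ at $j$. The value in all coordinates $(j,\lambda,\cdot,\cdot)$ is then
an encoding of the $D$ labels at the indices used by $\lambda$ at $j$. For the encoding, list
all $D$-tuples of labels and map them to equally spaced points of $(0,\frac12]$.
\end{itemize}
The dimension is $k(s_0+2Gg)$, and the instance can be written down in time $2^{O(\ell)}$. We
give the box the \emph{weight} $\kappa^{-|F|}$. By~\eqref{eq:list}, the total weight is at
least $MB/16$. From now on, identify $Q$ with $\{0,\dots,\kappa-1\}$.

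\begin{lemma}\label{lem:yes}
In the yes case, all boxes fit into $B$ containers.
\end{lemma}

\begin{proof}
Suppose that Lemma~\ref{lem:cover} maps the record of a box to $(h,z)$. Put the box into
container $h$. In the index coordinate $i\in F$, it occupies $[z_i/\kappa,(z_i+1)/\kappa)$.
Its $\Ll$-intervals go to the left end and its $\Rr$-intervals to the right end.

Take two boxes in the same container. If their tuples $z$ differ at a common index, the boxes
are disjoint. Otherwise they have different shapes, and the same labels at all common
indices. In the coordinate given by (A2), their values are then equal, so their intervals are
disjoint.
\end{proof}

\begin{lemma}\label{lem:no}
In the no case, for large $n$, every container holds weight at most $3^{-k}M/16$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:side}, which loses a factor of at most $4^k$, and consider only the
surviving boxes. For $z\in Q^s$, let $X(z)$ be the set of boxes whose projection to the index
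coordinates contains $z/\kappa$. A box with index set $F$ lies in $X(z)$ for exactly one value
of $z_F$, regardless of the other coordinates. So the surviving weight is the mean of
$|X(z)|$. Two boxes of $X(z)$ must be separated in a lettered coordinate, where they have the
letters $\Ll$ and $\Rr$. In particular their shapes differ, and $|X(z)|\le M$.

Two boxes are \emph{tied} at $i$ if both have the index $i$, with the same label. For
$b\in X(z)$, let $\Gamma(b)$ be the set of indices of $b$ at which it is tied with fewer than
$t_0$ boxes of $X(z)$, itself included. Call $z$ \emph{bad} if $|\Gamma(b)|<\gamma s$ for some
$b\in X(z)$.

We claim that at most a fraction $1/M$ of all $z$ are bad. Otherwise, use the pigeonhole
principle to fix the shape of $b$, with index set $F$, and for each $i\in F$ the set
$\mathcal T_i$ of shapes of the boxes tied with $b$ at $i$. Then fix the coordinates of $z$
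outside $F$. This leaves a set $E\subseteq Q^F$ of density bounded away from $0$ independently
of $n$. Different points of $E$ give different boxes $b$, so Lemma~\ref{lem:depend} applies by
(A1).

Suppose that a shape in $\mathcal T_i$ lacks the index $a\in F$. If $z,z'\in E$ differ only in
coordinate $a$, then $X(z)$ and $X(z')$ contain the same box of this shape. So the label of $b$
at $i$ is the same for $z$ and $z'$, and $a\notin S_i$. By (A3), it follows that
$|S_i|<\gamma s$ whenever $|\mathcal T_i|\ge t_0$. Lemma~\ref{lem:depend} now gives
$|\Gamma(b)|\ge\gamma s$, a contradiction.

Now let $z$ not be bad. For $b\in X(z)$, let $J(b)$ be the set of positions that contain at
least $\gamma s_0/2$ indices of $\Gamma(b)$. Then $|J(b)|\ge\gamma k/2$. Let $Z_j(b)$ be the set
of keys that use no index of $\Gamma(b)$ at $j$. For $j\in J(b)$ we have
$|Z_j(b)|\le(1-\gamma/2)^DG\le\delta G$.

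Draw an arc from $b$ to every other box of $X(z)$ that is tied with $b$ at an index of
$\Gamma(b)$. All outdegrees are less than $st_0$, so there is an independent set of size at
least $|X(z)|/(2st_0)$. It has a subset $X'$ of size at least $2^{-k}|X(z)|/(2st_0)$ on which
$J(b)$ is a fixed set $J$. Mark the words of the boxes in $X'$ as follows. Use the sets
$Z_j(b)$. If $b$ holds $\lambda$ at $j$, let $v_{j\lambda}(b)$ be the rank of its value among the
different values that occur there in $X'$. Otherwise let $v_{j\lambda}(b)=1$.

Take two boxes of $X'$. They are separated in some coordinate $(j,\lambda,a,\eps)$.
By~\eqref{eq:LR}, their keys at $j$ differ, the smaller one is $\lambda$, and the relevant entry
of $\theta$ is $\eps$. If position $j$ is blind, their marked words do not collide. If it is not
blind, then $\lambda$ uses an index in the set $\Gamma$ of one of the two boxes. They are not
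tied at this index, so their values differ. Lemma~\ref{lem:side} gives $\eps(v_\Ll-v_\Rr)<0$,
that is, $o_j=-\eps$. Again the marked words do not collide.

By (A4) we have $|X'|\le6\cdot2^{-5k}M$, and hence $|X(z)|\le12st_02^{-4k}M$. The bad points add
at most $1$ to the mean of $|X(z)|$. So the container holds weight at most
$4^k(12st_02^{-4k}M+1)$. Since $s=O(k)$, this is at most $3^{-k}M/16$ for large $k$.
\end{proof}

\subsection{Orthogonal Bin Packing Problem}

\begin{theorem}\label{thm:main}
There are absolute constants $c>0$ and $d_0$ such that, under ETH, the following holds for every
fixed $d\ge d_0$. No polynomial-time computable lower bound for OBPP-$d$ has ratio $2^{cd}$, and
no polynomial-time algorithm always packs into $2^{cd}\,\OPT+O(1)$ containers.
\end{theorem}

\begin{proof}
Let $k=\lfloor(d-1)/(s_0+2Gg)\rfloor$, and pad the instance with sizes $1$ to dimension $d$.
Choose $c$ and $d_0$ so that $k$ is large enough and $cd\le k$. In the yes case $\OPT\le B$, by
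Lemma~\ref{lem:yes}. In the no case $\OPT\ge3^kB$, by Lemma~\ref{lem:no}. As $B$ tends to infinity
with $n$, a bound of ratio $2^{cd}$ distinguishes the two cases for large $n$. If it were computable
in polynomial time, we could decide 3SAT in time $2^{O(\ell)}$. But
$\ell=m_0^{0.6}(\log m_0)^{O(1)}=o(m_0)$, which contradicts ETH.
\end{proof}

\subsection{Strip Packing and Knapsack Problems}

\begin{coro}
Under ETH, for every fixed $d\ge d_0$, no polynomial-time algorithm approximates SPP-$d$
asymptotically, or OKP-$d$, within the factor $2^{cd}$.
\end{coro}

\begin{proof}
For SPP-$d$, take one of the padding coordinates as the height. In the yes case, height $B$
suffices. In the no case, every horizontal cross-section meets boxes of weight at most $3^{-k}M/16$.
Integrating shows that the height is at least $3^kB$.

For OKP-$d$, use the weights as objective values. In the yes case, one of the $B$ containers holds
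weight at least $M/16$. In the no case, no container holds more than $3^{-k}M/16$.
\end{proof}

Factors $2^{O(d)}$ are achievable for both problems~\cite{Cap,Sha}.

\section{Conclusions}

We have turned the lower bound of Fekete and Schepers into a two-sided estimate with a factor
smaller than the harmonic one, and we have shown that the exponential growth of this factor cannot be
avoided. For conservative scales this holds unconditionally. Under ETH it holds for every bound that
can be computed in polynomial time.

We have not determined the base of the exponential. For conservative scales it lies between
$(7/6)^{1/7}>1.022$ and $1.675$. The constant $c$ in Theorem~\ref{thm:main} is very small and $d_0$ is
very large, so that theorem says nothing about the dimensions that occur in practice. Our reduction
also takes more than polynomial time. We do not know whether ETH can be replaced by
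$\mathrm{P}\ne\mathrm{NP}$, or whether a much better ratio is possible in quasi-polynomial time.

\begin{thebibliography}{99}
\small

\bibitem{AIM} S.~Aaronson, R.~Impagliazzo, and D.~Moshkovitz. AM with multiple Merlins.
In \emph{Proc.\ CCC}, 2014.

\bibitem{BCKS} N.~Bansal, J.~R. Correa, C.~Kenyon, and M.~Sviridenko. Bin packing in multiple
dimensions: inapproximability results and approximation schemes. \emph{Math.\ Oper.\ Res.}, 31, 2006.

\bibitem{BK} N.~Bansal and A.~Khan. Improved approximation algorithm for two-dimensional bin
packing. In \emph{Proc.\ SODA}, 2014.

\bibitem{BKRS} G.~Belov, V.~Kartak, H.~Rohling, and G.~Scheithauer. Conservative scales in packing
problems. \emph{OR Spectrum}, 35, 2013.

\bibitem{Ben} J.~L. Bentley. Multidimensional divide-and-conquer. \emph{Comm.\ ACM}, 23, 1980.

\bibitem{Blo} A.~Blokhuis. On the Sperner capacity of the cyclic triangle.
\emph{J.\ Algebraic Combin.}, 2, 1993.

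\bibitem{CFGLS} A.~R. Calderbank, P.~Frankl, R.~L. Graham, W.-C.~W. Li, and L.~A. Shepp. The Sperner
capacity of linear and nonlinear codes for the cyclic triangle. \emph{J.\ Algebraic Combin.}, 2, 1993.

\bibitem{Cap} A.~Caprara. Packing $d$-dimensional bins in $d$ stages.
\emph{Math.\ Oper.\ Res.}, 33, 2008.

\bibitem{CM} A.~Caprara and M.~Monaci. Bidimensional packing by bilinear programming.
\emph{Math.\ Program.}, 118, 2009.

\bibitem{CC} M.~Chleb\'{\i}k and J.~Chleb\'{\i}kov\'a. Hardness of approximation for orthogonal
rectangle packing and covering problems. \emph{J.\ Discrete Algorithms}, 7, 2009.

\bibitem{CKPT} H.~I. Christensen, A.~Khan, S.~Pokutta, and P.~Tetali. Approximation and online
algorithms for multidimensional bin packing: a survey. \emph{Comput.\ Sci.\ Rev.}, 24, 2017.

\bibitem{Din} I.~Dinur. The PCP theorem by gap amplification. \emph{J.\ ACM}, 54, 2007.

\bibitem{FK} U.~Feige and J.~Kilian. Zero knowledge and the chromatic number.
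\emph{J.\ Comput.\ System Sci.}, 57, 1998.

\bibitem{FS} S.~P. Fekete and J.~Schepers. A general framework for bounds for higher-dimensional
orthogonal packing problems. arXiv:cs/0402044, 2004.

\bibitem{FHLT} M.~Friesen, A.~Hamed, T.~Lee, and D.~O. Theis. Fooling-sets and rank.
arXiv:1208.2920.

\bibitem{GMO} I.~Giacomelli, J.~Madsen, and C.~Orlandi. ZKBoo: faster zero-knowledge for Boolean
circuits. In \emph{Proc.\ USENIX Security}, 2016.

\bibitem{HLW} S.~Hoory, N.~Linial, and A.~Wigderson. Expander graphs and their applications.
\emph{Bull.\ Amer.\ Math.\ Soc.}, 43, 2006.

\bibitem{IPZ} R.~Impagliazzo, R.~Paturi, and F.~Zane. Which problems have strongly exponential
complexity? \emph{J.\ Comput.\ System Sci.}, 63, 2001.

\bibitem{IKOS} Y.~Ishai, E.~Kushilevitz, R.~Ostrovsky, and A.~Sahai. Zero-knowledge from secure
multiparty computation. In \emph{Proc.\ STOC}, 2007.

\bibitem{KKR} D.~Kar, A.~Khan, and M.~Rau. Improved approximation algorithms for three-dimensional
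bin packing. In \emph{Proc.\ ICALP}, 2025. arXiv:2503.08863.

\bibitem{KW} D.~J. Kleitman and K.~J. Winston. On the number of graphs without 4-cycles.
\emph{Discrete Math.}, 41, 1982.

\bibitem{Lov} L.~Lov\'asz. On the Shannon capacity of a graph.
\emph{IEEE Trans.\ Inform.\ Theory}, 25, 1979.

\bibitem{Man} P.~Manurangsi. Almost-polynomial ratio ETH-hardness of approximating densest
$k$-subgraph. In \emph{Proc.\ STOC}, 2017.

\bibitem{PY} C.~H. Papadimitriou and M.~Yannakakis. Optimization, approximation, and complexity
classes. \emph{J.\ Comput.\ System Sci.}, 43, 1991.

\bibitem{RS} A.~Ray and S.~Sandeep. Improved hardness of approximation for geometric bin packing.
arXiv:2301.09272.

\bibitem{Raz} A.~A. Razborov. Quantum communication complexity of symmetric predicates.
\emph{Izv.\ Math.}, 67, 2003.

\bibitem{Sha} E.~Sharma. Harmonic algorithms for packing $d$-dimensional cuboids into bins.
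arXiv:2011.10963.

\bibitem{She} A.~A. Sherstov. The pattern matrix method. \emph{SIAM J.\ Comput.}, 40, 2011.

\end{thebibliography}

\end{document}
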